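\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\spec}{sp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bU}{\mathbf{U}}

\title{On Cayley graphs of intermediate growth with pure point spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Laplacian on an infinite Cayley graph of subexponential growth can have pure point spectrum. The examples are the permutational wreath products of a nontrivial finite group with a spinal group acting on the binary tree. All of them admit an orthonormal basis of finitely supported eigenfunctions, with eigenvalues dense in the union of two intervals. Among them is a torsion group of growth $\exp(n^{0.767\dots})$ with an $8$-regular Cayley graph, and there are examples of growth $\exp(n^\beta)$ for every larger $\beta<1$.

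The proof rests on a percolation process with dependence of infinite range on the spinal group. We show that its clusters are finite by comparing them with a subcritical branching process on the tree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The spectral measure of the simple random walk on a Cayley graph carries a good deal of geometric information. By Kesten's theorem, for instance, its support detects amenability. Much less is understood about the way the geometry of the group constrains the \emph{type} of this measure. For free and free abelian groups with their usual generators it is absolutely continuous. The opposite extreme, a pure point spectrum, was discovered by Grigorchuk and \.Zuk on the lamplighter group $\Z/2\Z\wr\Z$~\cite{GZ01}, and led to a counterexample to a strong form of the Atiyah conjecture~\cite{GLSZ00}. Further examples were found on the groups $F\wr\Z$ with $F$ finite~\cite{DS02}, on Diestel--Leader graphs~\cite{BW05} and on horocyclic products of several trees~\cite{BNW08}. Lehner, Neuhauser and Woess~\cite{LNW08} proved that the switch--walk--switch walk on a wreath product $F\wr G$ has pure point spectrum whenever site percolation on $G$ with parameter $1/|F|$ has only finite clusters.

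All these graphs grow exponentially. Slowly growing graphs with pure point spectrum are known among fractal graphs~\cite{Tep98} and Schreier graphs~\cite{GNP}, but they are far from being vertex-transitive. In fact an infinite Cayley graph of polynomial growth never has pure point spectrum, as we recall in Proposition~\ref{prop:polynomial}. To our knowledge, the remaining case has been open: \emph{can a Cayley graph of intermediate growth have pure point spectrum?} The purpose of this paper is to answer this question in the affirmative.

We start from a spinal group $G_\omega$ acting on the binary tree. It is generated by an involution $a$ and a subgroup $B\cong(\Z/2\Z)^m$ that fixes the ray $\rho=111\dots$, and it depends on a sequence $\omega$ in a set $\Omega_m$ described in Section~\ref{sec:preliminaries}. For $m=2$ these are Grigorchuk's groups~\cite{Gri84}. Let $X$ be the orbit of $\rho$ and let $F$ be a finite group. We consider the permutational wreath product
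\[
W_\omega=F\wr_X G_\omega,\qquad\text{generated by}\quad S=\{a\}\cup\big((B\times F)\setminus\{1\}\big),
\]
where $F$ stands for the lamp at $\rho$. The growth of such groups was studied by Bartholdi and Erschler~\cite{BE12,BE14}, who showed that it is often intermediate. We denote by $M$ the Markov operator on the Cayley graph of $(W_\omega,S)$, and we prove the following.

\begin{restatable}{thm}{mainthm}
\label{thm:main}
Let $m\ge1$, $\omega\in\Omega_m$, and let $F$ be any nontrivial finite group. Then $\ell^2(W_\omega)$ has an orthonormal basis of finitely supported eigenfunctions of $M$. With $N=|S|=2^m|F|$, the eigenvalues form a dense subset of
\[
\spec(M)=\left[-\frac2N,0\right]\cup\left[1-\frac2N,1\right].
\]
\end{restatable}

Let $\eta\approx2.4675$ be the positive root of $x^3-x^2-2x-4$ and let $\alpha=\log2/\log\eta\approx0.7674$.

\begin{restatable}{cor}{growthcor}
\label{cor:growth}
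There is a torsion group of growth $\exp(n^\alpha)$ with an $8$-regular Cayley graph whose spectrum is pure point and equal to $[-\frac14,0]\cup[\frac34,1]$.

Moreover, every function $f\colon\R_+\to\R_+$ such that $f(2r)\le f(r)^2\le f(\eta r)$ for all large $r$, and $f(r)\to\infty$, is equivalent to the growth function of a Cayley graph with pure point spectrum.
\end{restatable}

The second statement covers $\exp(n^\beta)$ for all $\beta\in[\alpha,1]$, as well as $\exp(n/\log n)$. So there are uncountably many quasi-isometry classes of examples of intermediate growth. Nor is the phenomenon confined to one generating set.

\begin{restatable}{thm}{generatorsthm}
\label{thm:generators}
Under the assumptions of Theorem~\ref{thm:main}, every finite subset of $W_\omega\setminus\{1\}$ is contained in a finite symmetric generating set whose Markov operator has an orthonormal basis of finitely supported eigenfunctions.
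\end{restatable}

Like ordinary lamplighters, the groups $W_\omega$ have an infinite locally finite normal subgroup. We can, however, come arbitrarily close to a pure point spectrum with the spinal groups themselves. This contrasts with their Schreier graphs on the boundary of the binary tree, where the spectral measures are absolutely continuous~\cite{GNP}.

\begin{restatable}{cor}{spinalcor}
\label{cor:spinal}
For every $m\ge3$ and $\varepsilon>0$ there is $\omega\in\Omega_m$ such that the atoms of the Kesten spectral measure on the Cayley graph of $G_\omega$, with generators $\{a\}\cup(B\setminus\{1\})$, have total mass greater than $1-\varepsilon$.
\end{restatable}

We pass from lamps to percolation by the method of~\cite{DS02,LNW08}. The difficulty lies in the percolation process that results. The independent random variables are indexed by $X$, and an element $g\in G_\omega$ is open when the point $g\rho$ is. Thus entire cosets of an infinite subgroup are open or closed together. In the first Grigorchuk group a path of length $n$ involves only $O(n^\alpha)$ of these variables, and one can reach distance $n$ along a path that involves only $O(\log n)$ of them~\cite[Section~4]{BE12}. The first fact is the very reason why $W_\omega$ grows subexponentially, and it defeats the usual counting of open paths, however small the parameter. We count rays in the binary tree instead. An infinite cluster forces the existence of a ray along which a certain local pattern occurs at every level, and we show that such rays do not exist when the parameter is at most $\frac12$. The spectrum as a set is then found with an argument of Grigorchuk, Nagnibeda and P\'erez~\cite{GNP}.

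\vspace{1em}

Section~\ref{sec:preliminaries} contains the definitions. In Section~\ref{sec:clusters} we introduce the percolation process and prove that its clusters are finite. The eigenfunctions are constructed in Section~\ref{sec:eigenfunctions}. In Section~\ref{sec:spectra} we complete the proof of Theorem~\ref{thm:main} and derive the two corollaries. Section~\ref{sec:generators} treats other generating sets.

\section{Preliminaries}
\label{sec:preliminaries}

We identify the vertices of the rooted binary tree with the finite words on $\{0,1\}$, and its boundary with the infinite words. We write $\bar y=1-y$ for a letter $y$, and $\sigma$ for the shift on sequences. Let $\rho=111\dots$, and let $X$ be the set of infinite words with finitely many zeros. Groups act on the left.

\begin{dfn}(\textbf{Spinal groups})
Let $a$ be the automorphism of the tree that changes the first letter, and let $A=\{1,a\}$. Let $B=(\Z/2\Z)^m$ and let $\omega=\omega_0\omega_1\dots$ be a sequence of homomorphisms $B\to A$. Each $b\in B$ defines an automorphism $b_\omega$ by
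\[
b_\omega(0w)=0\,\omega_0(b)(w),\qquad b_\omega(1w)=1\,b_{\sigma\omega}(w).
\]
We write $b$ for $b_\omega$ when the sequence is clear. The group $G_\omega$ is generated by $a$ and the $b_\omega$. It preserves $X$, and $B$ fixes $\rho$.

Let $\Omega_m$ be the set of sequences of \emph{epimorphisms} such that $\bigcap_{n}\Ker(\omega_n)=1$. For $\omega\in\Omega_m$ we call $G_\omega$ a \emph{spinal group}.
\end{dfn}

For $\omega\in\Omega_m$ the group $B$ embeds in $G_\omega$, and $G_\omega$ is transitive on $X$. The first Grigorchuk group corresponds to $m=2$ and to a sequence that runs cyclically through the three epimorphisms. It is customary to impose the condition on the kernels for every tail of $\omega$~\cite{BS01}, and the resulting groups are amenable~\cite{JNS16}. So are ours: a subgroup of finite index in $G_\omega$ embeds in a finite power of $G_{\sigma^n\omega}$, and for large $n$ the latter is spinal in the customary sense, possibly with a smaller $m$.

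\begin{dfn}(\textbf{Permutational wreath products})
Let $F$ be a finite group of order $q\ge2$ and let $F_x$, $x\in X$, be copies of it. We set
\[
W_\omega=F\wr_XG_\omega=\Big(\bigoplus_{x\in X}F_x\Big)\rtimes G_\omega,
\]
where $G_\omega$ permutes the copies, so that $gF_xg^{-1}=F_{gx}$. For $\omega\in\Omega_m$, the subgroups $B$ and $F_\rho$ commute and generate $H=B\times F$, of order $N=2^mq$. The set $S=\{a\}\cup(H\setminus\{1\})$ is symmetric, has $N$ elements and generates $W_\omega$.
\end{dfn}

\begin{dfn}(\textbf{Markov operator})
For a group $W$ we identify $\C[W]$ with the space of finitely supported functions in $\ell^2(W)$. An element $D\in\C[W]$ acts on $\ell^2(W)$ by the right convolution $f\mapsto fD$, which commutes with left translations. We denote by $\tau(D)$ the coefficient of $1$ in $D$. The \emph{Markov operator} of a finite symmetric generating set $S$ is $M=\frac1{|S|}\sum_{s\in S}s$. Its \emph{Kesten spectral measure} $\mu$ is its spectral measure at the vector $1\in\C[W]$, so that $\int x^n\,d\mu(x)=\tau(M^n)$. The spectrum is \emph{pure point} if the eigenfunctions span a dense subspace or, equivalently, if $\mu$ is purely atomic.
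\end{dfn}

Two growth functions $f$ and $g$ are equivalent if $f(r)\le g(cr)$ and $g(r)\le f(cr)$ for some $c$ and all large $r$.

\section{Percolation on spinal groups}
\label{sec:clusters}

We will argue by induction on $|B|$, so in this section $B$ may be trivial and $\omega$ is an arbitrary sequence of homomorphisms $B\to A$.

Let $U\subset X$. We say that $g\in G_\omega$ is \emph{open} for $U$ if $g\rho\in U$. Consider the graph on $G_\omega$ in which every $g$ is joined to $ga$, and every open $g$ is joined to all $gb$ with $b\in B$. This relation is symmetric, because $gb\rho=g\rho$. The \emph{cluster} $C_\omega(U)$ is the connected component of $1$. The following properties are immediate.
\begin{enumerate}
\item[(C1)] $C_\omega(U)$ increases with $U$.
\item[(C2)] The connected component of $g$ is $g\,C_\omega(g^{-1}U)$.
\item[(C3)] If $C_\omega(U)\rho\subset Y$, then $C_\omega(U\cap Y)=C_\omega(U)$.
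\item[(C4)] If $U$ contains neither $0\rho=a\rho$ nor $1\rho=\rho$, then $C_\omega(U)=A$, and it has no open element.
\end{enumerate}

\begin{thm}
\label{thm:percolation}
Let $\bU$ be the random subset of $X$ that contains each point independently with probability $p\le\frac12$. Then, for every $B$ and $\omega$, the cluster $C_\omega(\bU)$ is almost surely finite.
\end{thm}

The proof uses three deterministic lemmas. The first one is a form of the recursion for inverted orbits from~\cite{BE12}.

For a finite word $v$, put $U_v=\{w\in X\mid vw\in U\}$. For $g\in G_\omega$ and a letter $y$, define the section $g_y$ by
\[
g(xw)=y\,g_y(w),\qquad\text{where } x=g^{-1}(y).
\]
Note that sections are indexed by the image letter. Let $\epsilon=\epsilon(g)$ be the image of the letter $1$ under $g$. The triple $(\epsilon,g_0,g_1)$ determines $g$, and the definitions give
\begin{gather}
g\rho=\epsilon\,g_\epsilon(\rho),\qquad ga\rho=\bar\epsilon\,g_{\bar\epsilon}(\rho),
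\label{eq:position}\\
(ga)_y=g_y,\qquad (gb_\omega)_\epsilon=g_\epsilon\, b_{\sigma\omega},\qquad (gb_\omega)_{\bar\epsilon}=g_{\bar\epsilon}\,\omega_0(b).
\label{eq:sections}
\end{gather}
In particular $g_0,g_1\in G_{\sigma\omega}$. Suppose that $g$ travels along a path in $C_\omega(U)$ issued from $1$. By~\eqref{eq:position} and~\eqref{eq:sections}, the pair $(g_0,g_1)$ starts at $(1,1)$ and changes only by the following \emph{moves}. A move of \emph{type} $y\in\{0,1\}$ and \emph{label} $b\in B$ is possible only if $g_y$ is open for $U_y$, and its effect is
\[
g_y\longmapsto g_y\,b,\qquad g_{\bar y}\longmapsto g_{\bar y}\,\omega_0(b).
\]

\begin{lem}
\label{lem:sections}
If $g\in C_\omega(U)$, then $g_y\in C_{\sigma\omega}(U_y)$ for $y=0,1$. Hence, if $C_\omega(U)$ is infinite, so is one of $C_{\sigma\omega}(U_0)$, $C_{\sigma\omega}(U_1)$.
\end{lem}
\begin{proof}
A move multiplies $g_y$ either by an element of $A$ or by an element of $B$, and in the second case $g_y$ is open for $U_y$.
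\end{proof}

We say that a cluster is \emph{linked} if it contains an element $g$ such that $g$ and $ga$ are both open.

\begin{lem}
\label{lem:linked}
If $C_\omega(U)$ is not linked, then it is finite. If it is linked, then each of the three sets $U$, $U_0$, $U_1$ meets $\{0\rho,1\rho\}$.
\end{lem}
\begin{proof}
Suppose that the cluster is not linked. If neither $1$ nor $a$ is open, it equals $A$. Otherwise let $h\in A$ be open. The elements of $hB$ are open and lie in the cluster, so no element of $hBa$ is open. No edge leaves $hB\cup hBa$, which is therefore the whole cluster.

Suppose now that $g,ga\in C_\omega(U)$ are open. By~\eqref{eq:position}, $g_y$ is open for $U_y$ for both letters $y$. By Lemma~\ref{lem:sections}, each of $C_\omega(U)$, $C_{\sigma\omega}(U_0)$, $C_{\sigma\omega}(U_1)$ contains an open element, and we apply (C4).
\end{proof}

The next lemma is the main step. It says that a section whose cluster is not linked essentially confines the \emph{other} section to a group with a smaller $B$. Let $B'=\Ker(\omega_0)$ and let $\omega'$ be the sequence of restrictions of $\omega_1,\omega_2,\dots$ to $B'$. Then $G_{\omega'}$ is the subgroup of $G_{\sigma\omega}$ generated by $a$ and $B'$.

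\begin{lem}
\label{lem:confine}
Let $\{y,z\}=\{0,1\}$. Suppose that $C_{\sigma\omega}(U_y)$ is not linked, and that $C_{\omega'}(b_{\sigma\omega}^{-1}U_z)$ is finite for every $b\in B$. Then $C_\omega(U)$ is finite.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:sections} and~\ref{lem:linked}, the section $g_y$ takes finitely many values on $C_\omega(U)$. We have to show the same for $g_z$. Consider the finite set
\[
K=\bigcup_{b\in B}b_{\sigma\omega}\,C_{\omega'}(b_{\sigma\omega}^{-1}U_z)\subset G_{\sigma\omega}.
\]
It contains the image of $B$, it satisfies $KA=K$, and $kB'\subset K$ whenever $k\in K$ is open for $U_z$.

Follow a path in $C_\omega(U)$ issued from $1$. We claim that $g_z\in K$ immediately before and after each move of type $y$. Until the first such move $g_z$ stays in the image of $B$. A move of type $y$ multiplies $g_z$ by an element of $A$, so it preserves the condition $g_z\in K$.

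It remains to examine a nonempty run of moves of type $z$ lying between two moves of type $y$. Let $h$ and $k\in K$ be the values of $g_y$ and $g_z$ at the start of the run, and let $c\in B$ be the product of its labels. At the end of the run these values are $h\,\omega_0(c)$ and $kc$. The element $h$ is open for $U_y$, because a move of type $y$ has just been made and $B$ fixes $\rho$. The element $h\,\omega_0(c)$ is open as well, because another such move follows. Since $h$ lies in $C_{\sigma\omega}(U_y)$, which is not linked, we get $\omega_0(c)=1$, that is, $c\in B'$. Finally, $k$ is open for $U_z$, because the first move of the run was possible. Hence $kc\in K$, and the claim follows by induction.

After the last move of type $y$, or throughout the path if there is none, $g_z$ is only multiplied by elements of $B$. Thus $g_z\in KB$ for all $g\in C_\omega(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:percolation}]
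By (C1) we may take $p=\frac12$. We use induction on $|B|$, for all sequences $\omega$ at once. If some $\omega_n$ is trivial, then by~\eqref{eq:sections} the sections of all elements of $G_{\sigma^n\omega}$ lie in the image of $B$. So this group is finite, and so is $G_\omega$. This settles in particular the case $|B|=1$. From now on all the $\omega_n$ are onto, so their kernels are proper subgroups of $B$.

\smallskip
\emph{Reduction to a problem on the tree.} For a vertex $v$ of the tree, let $x(v)=1$ if $v\rho\in\bU$ and $x(v)=0$ otherwise. We say that $v$ is
\begin{itemize}
\item \emph{alive} if $x(v0)=1$ or $x(v1)=1$, that is, if $\bU_v$ meets $\{0\rho,1\rho\}$;
\item \emph{good} if $v$, $v0$ and $v1$ are all alive;
\item \emph{infinite} if $C_{\sigma^{|v|}\omega}(\bU_v)$ is infinite.
\end{itemize}
Each set $\bU_v$, and its image under any fixed permutation of $X$, has the law of $\bU$. By the induction hypothesis, almost surely the finiteness assumption of Lemma~\ref{lem:confine} holds for the pair $(\sigma^{|v|}\omega,\bU_v)$, for all vertices $v$ and both letters $z$. On this event every infinite vertex has three properties. It is alive, by (C4). It has an infinite child, by Lemma~\ref{lem:sections}. And both of its children are good, since their clusters are linked by Lemma~\ref{lem:confine}, so that Lemma~\ref{lem:linked} applies.

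Call a vertex $v$ \emph{admissible} if, for each proper prefix $u$ of $v$, the vertex $u$ is alive and the child of $u$ which is not a prefix of $v$ is good. The root is admissible. If the root is infinite, then by following infinite children we find admissible vertices on every level. It suffices to show that this has probability zero.

\smallskip
\emph{Counting admissible vertices.} We have $x(u1)=x(u)$ for every $u$. The points $\rho$ and $u0\rho$, where $u$ runs over all vertices, are distinct. Hence $x(\emptyset)$ and the $x(u0)$ are independent fair bits. We say that the bit $x(u0)$ is \emph{drawn at $u$}. The value $x(v)$ and the admissibility of $v$ are determined by $x(\emptyset)$ and the bits drawn outside the subtree rooted at $v$. They are therefore independent of the bits drawn in this subtree.

If $x(u)=1$, then $u$ and $u1$ are alive, so $u$ is good if and only if $x(u0)=1$ or $x(u00)=1$. If $x(u)=0$, then $u$ is good if and only if $x(u0)=1$ and $x(u10)=1$. These bits are drawn in the subtree rooted at $u$. Thus, conditionally on all the other bits, $u$ is good with probability $\frac34$ if $x(u)=1$, and with probability $\frac14$ if $x(u)=0$.

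Give a vertex $v$ weight $4$ if $x(v)=1$ and weight $1$ if $x(v)=0$. Let $v$ be admissible. A child of $v$ is admissible exactly when $v$ is alive and the other child is good. Given the values of $x$ at the two children, the expected total weight of the admissible children of $v$ is therefore
\[
\begin{cases}
2\cdot4\cdot\frac34=6 & \text{if both values are }1,\\[2pt]
4\cdot\frac14+1\cdot\frac34=\frac74 & \text{if the values differ},\\[2pt]
0 & \text{if both values are }0.
\end{cases}
\]
Now average over the bit $x(v0)$, recalling that $x(v1)=x(v)$. If $v$ has weight $4$ we obtain $\frac12(6+\frac74)=\frac{31}8$, and if $v$ has weight $1$ we obtain $\frac12\cdot\frac74=\frac78$. In both cases this is at most $\frac{31}{32}$ times the weight of $v$.

The expected weight of the root is $\frac52$, so the expected total weight of the admissible vertices on level $n$ is at most $\frac52\left(\frac{31}{32}\right)^n$. This bounds the probability that there is such a vertex, and it tends to zero.
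\end{proof}

\section{Eigenfunctions and spectral measures}
\label{sec:eigenfunctions}

From now on $\omega\in\Omega_m$. We write $C(U)$ for $C_\omega(U)$, and $\bU$ denotes the random set of Theorem~\ref{thm:percolation} with $p=1/q\le\frac12$. We turn finite clusters into eigenfunctions by means of the projections used in~\cite{DS02} and~\cite{LNW08} for ordinary wreath products.

For $x\in X$ and for finite sets $U\subset Y\subset X$, define the following elements of $\C[W_\omega]$:
\[
e_x=\frac1q\sum_{f\in F_x}f,\qquad e_Y=\prod_{x\in Y}e_x,\qquad P_{Y,U}=\prod_{x\in U}e_x\prod_{x\in Y\setminus U}(1-e_x).
\]
The $e_x$ are commuting self-adjoint idempotents, and $ge_x=e_{gx}g$ for $g\in G_\omega$. For fixed $Y$ the $P_{Y,U}$ are mutually orthogonal projections with sum $1$, and
\begin{equation}
\label{eq:trace}
\|P_{Y,U}\|_2^2=\tau(P_{Y,U})=\Big(\frac1q\Big)^{|U|}\Big(1-\frac1q\Big)^{|Y\setminus U|}=\mathbb P(\bU\cap Y=U).
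\end{equation}

\begin{prop}
\label{prop:basis}
Let $D=\sum_{i=1}^kc_i\,e_{Y_i}s_i$ be a self-adjoint element of $\C[W_\omega]$, where $c_i\in\C$, the sets $Y_i\subset X$ are finite, and $s_i\in C(Y_i)$. Then $\ell^2(W_\omega)$ has an orthonormal basis of finitely supported eigenfunctions of $D$.
\end{prop}
\begin{proof}
Let $Z=\{\rho\}\cup Y_1\cup\dots\cup Y_k$. Given a finite set $Y\subset X$, call $U\subset Y$ \emph{enclosed} if $C(U)$ is finite and $gZ\subset Y$ for all $g\in C(U)$.

Let $U$ be enclosed and let $g\in C(U)$. Since $gY_i\subset Y$, we have
\begin{equation}
\label{eq:action}
(P_{Y,U}\,g)\,e_{Y_i}s_i=P_{Y,U}\,e_{gY_i}\,gs_i=
\begin{cases}
P_{Y,U}\,gs_i & \text{if } gY_i\subset U,\\
0 & \text{otherwise.}
\end{cases}
\end{equation}
In the first case (C1) and (C2) give $gs_i\in g\,C(Y_i)\subset g\,C(g^{-1}U)=C(U)$. Hence the span of $\{P_{Y,U}\,g\mid g\in C(U)\}$ is a finite-dimensional subspace of $\C[W_\omega]$ invariant under $D$. As $D$ is self-adjoint, $P_{Y,U}$ is a finite sum of finitely supported eigenfunctions.

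Let $\mathcal E$ be the closed span of all finitely supported eigenfunctions. By~\eqref{eq:trace},
\[
\operatorname{dist}(1,\mathcal E)^2\le\Big\|1-\sum_{U\text{ enclosed}}P_{Y,U}\Big\|_2^2=\mathbb P(\bU\cap Y\text{ is not enclosed}).
\]
By Theorem~\ref{thm:percolation}, $C(\bU)$ is almost surely finite. As soon as $Y$ contains the finite set $C(\bU)Z$, the set $\bU\cap Y$ is enclosed, by (C3). So the right-hand side tends to $0$ as $Y$ increases to $X$, and $1\in\mathcal E$. The space $\mathcal E$ is invariant under left translations, hence $\mathcal E=\ell^2(W_\omega)$.

For each eigenvalue, the finitely supported eigenfunctions form a vector space of at most countable dimension. Applying the Gram--Schmidt process in each of these spaces gives the basis.
\end{proof}

The Markov operator of $S$ is of the required form. Indeed,
\begin{equation}
\label{eq:markov}
NM=a-1+q\sum_{b\in B}e_\rho\, b,
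\end{equation}
where $1,a\in C(\emptyset)$ and $B\subset C(\{\rho\})$. This proves the first assertion of Theorem~\ref{thm:main}.

The proof also describes the Kesten spectral measure $\mu$. When $C(U)$ is finite, let $M_U$ be the symmetric matrix acting on $\ell^2(C(U))$ by
\[
NM_U\,\delta_g=\delta_{ga}-\delta_g+q\,\mathbf 1_U(g\rho)\sum_{b\in B}\delta_{gb},
\]
and let $\mu_U$ be its spectral measure at $\delta_1$.

\begin{cor}
We have $\mu=\mathbb E\,\mu_{\bU}$.
\end{cor}
\begin{proof}
Left multiplications by the $P_{Y,U}$ are mutually orthogonal projections commuting with the operator $M$. So $\mu$ is the sum over $U\subset Y$ of the spectral measures at the vectors $P_{Y,U}$. The vectors $P_{Y,U}\,g$, $g\in G_\omega$, have disjoint supports and equal norms. If $U$ is enclosed, then by~\eqref{eq:action} the operator $M$ acts on those with $g\in C(U)$ by the matrix $M_U$. The corresponding summand is thus $\mathbb P(\bU\cap Y=U)\,\mu_U$. The total mass of the other summands tends to $0$ as $Y$ increases to $X$, and almost surely $\mu_{\bU\cap Y}=\mu_{\bU}$ for large $Y$.
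\end{proof}

\begin{ex}
Let $Y=\{\rho,0\rho,00\rho\}$ and $U=\{\rho\}$. Then $C(U)=B\cup Ba$ and $U$ is enclosed. The functions $u=P_{Y,U}\sum_{b\in B}b$ and $v=ua$ satisfy
\[
u\cdot NM=(N-1)u+v,\qquad v\cdot NM=u-v.
\]
This gives the eigenvalues $\frac1{2N}\big(N-2\pm\sqrt{N^2+4}\big)$. For $m=2$ and $q=2$ they are $\frac18(3\pm\sqrt{17})$, with eigenfunctions supported on $64$ vertices.
\end{ex}

\section{Spectra and growth of the Cayley graphs}
\label{sec:spectra}

To find the spectrum as a set, we replace the sum over the finite subgroup $H$ by an involution in the group algebra. This is how the spectra of spinal groups are computed in~\cite[Section~6]{GNP}, following the result of Dudko and Grigorchuk~\cite{DG20} for $m=2$. We also need a consequence of Hulanicki's theorem~\cite{Hul66}: if $W$ is amenable and $\pi$ is a unitary representation of $W$, then $\spec(\pi(D))\subset\spec(D)$ for every self-adjoint $D\in\C[W]$.

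\mainthm*
\begin{proof}
The basis was constructed in Section~\ref{sec:eigenfunctions}, and its existence implies that the eigenvalues are dense in $\spec(M)$. Let
\[
t=\frac2N\sum_{h\in H}h-1,\qquad r=\frac N2,\qquad R=a+rt.
\]
Then $t$ is a self-adjoint involution and $NM=R+r-1$. So we have to prove that
\[
\spec(R)=\{\lambda\in\R\mid r-1\le|\lambda|\le r+1\}.
\]
We have $R^2=1+r^2+r(at+ta)$ and $\|at+ta\|\le2$, which gives the inclusion from left to right.

For the converse, let $\pi$ be the permutation representation of $W_\omega$ on $\ell^2(X)$, in which the lamps act trivially. Since all the $\omega_n$ are onto, the orbits of $B$ on $X$ are $\{\rho\}$ and the pairs $\{1^n00w,1^n01w\}$. Thus $\pi(t)$ is the permutation that fixes $\rho$ and exchanges the points of each pair. As $a$ has no fixed point, the orbit of $\rho$ under $\pi(a)$ and $\pi(t)$ is a half-line. Away from $\rho$, the operator $\pi(R)$ acts on it as the adjacency operator with edge weights alternately $1$ and $r$.

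The operator with these weights on $\Z$ has, for every real $\theta$, formal eigenfunctions of constant modulus with eigenvalues $\pm|1+re^{i\theta}|$. Their restrictions to long intervals give approximate eigenvectors of $\pi(R)$, so all these numbers lie in $\spec(\pi(R))$. The group $W_\omega$ is amenable, since it has a locally finite normal subgroup with amenable quotient. Hence they lie in $\spec(R)$.
\end{proof}

\growthcor*
\begin{proof}
Let $G_\omega$ be the first Grigorchuk group and let $F=\Z/2\Z$. Then $N=8$, and $W_\omega$ is an extension of two torsion groups. Its growth is equivalent to $\exp(n^\alpha)$ by~\cite{BE12}. More generally, by~\cite[Theorem~A and Remark~1.1]{BE14}, every function $f$ as in the statement is equivalent to the growth of $F\wr_XG_\omega$, for some Grigorchuk group $G_\omega$ and some nontrivial finite group $F$. Theorem~\ref{thm:main} applies to all these groups.
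\end{proof}

Intermediate growth cannot be improved to polynomial growth. This follows directly from known theorems, and we include the argument for completeness.

\begin{prop}
\label{prop:polynomial}
A Cayley graph of an infinite group of polynomial growth has only finitely many eigenvalues, and its spectrum is not pure point.
\end{prop}
\begin{proof}
The group is virtually nilpotent~\cite{Gro81}, so it is elementary amenable and the orders of its finite subgroups have a common multiple $\ell$. For such groups, Linnell~\cite{Lin93} proved that the von Neumann dimension of the kernel of any element of the complex group algebra lies in $\frac1\ell\Z$. Thus $\mu(\{\lambda\})\ge\frac1\ell$ for every eigenvalue $\lambda$, and there are at most $\ell$ eigenvalues. If the spectrum were pure point, a nonzero polynomial would vanish at the Markov operator $M$. But the powers of $M$ are linearly independent, since $M^n$ is the first of them whose support meets the sphere of radius $n$.
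\end{proof}

A finitely supported eigenfunction persists in any Cayley graph that has the same ball of a sufficiently large radius. We combine this remark with Grigorchuk's contraction argument~\cite{Gri84}.

\spinalcor*
\begin{proof}
Fix a periodic sequence $\zeta\in\Omega_{m-1}$ and let $F=\Z/2\Z$. The subgroup $H$ of $W_\zeta$ is then isomorphic to $(\Z/2\Z)^m$. Extend each $\zeta_i$ to $H$ by making it trivial on $F$. For $n\ge1$, let $\omega\in\Omega_m$ be a sequence that starts with $\zeta_0,\dots,\zeta_{n-1}$ and then runs cyclically through all epimorphisms $H\to A$. Both $W_\zeta$ and $G_\omega$ are generated by $A\cup H$. We claim that a word of length at most $2^n$ in these letters is trivial in one group if and only if it is trivial in the other.

The group $W_\zeta$ acts faithfully on $X\times F$. The letter $a$ exchanges the halves $0X\times F$ and $1X\times F$. A letter $h\in H$ acts on the first half as $\zeta_0(h)$ and on the second as the element $h$ of $W_{\sigma\zeta}$. For the first $n$ levels this is the recursion that defines $G_\omega$. A word of length at most $2^k$, $k\ge1$, has at most $2^{k-1}$ letters from $H$ once adjacent ones are multiplied together. Each of these contributes one letter to each of the two sections. After $n$ steps we obtain, in both groups, the same permutation of $\{0,1\}^n$ and the same $2^n$ words of length at most $1$. Since $A$ and $H$ embed in both $W_{\sigma^n\zeta}$ and $G_{\sigma^n\omega}$, the claim follows.

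By Theorem~\ref{thm:main} there is a finite sum $f$ of finitely supported eigenfunctions on $W_\zeta$ such that $\|1-f\|_2^2<\varepsilon$. For large $n$, the claim identifies a ball containing the supports of the summands, and their neighbours, with a ball in the Cayley graph of $G_\omega$. The summands are then eigenfunctions on $G_\omega$. The mass of the continuous part of the Kesten spectral measure is the squared distance from $1$ to the closed span of the eigenfunctions, so it is less than $\varepsilon$.
\end{proof}

\section{Other generating sets and weights}
\label{sec:generators}

Proposition~\ref{prop:basis} puts no restriction on the coefficients other than self-adjointness. So the conclusion persists if the terms $a$ and $e_\rho b$ in~\eqref{eq:markov} are given arbitrary real weights. We can also replace the spinal generators of $G_\omega$ by any others, provided that enough lamps are switched at each step.

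\generatorsthm*
\begin{proof}
Enlarge the given set to a finite set $E$ containing $S$. Let $\Sigma\subset G_\omega$ be a finite symmetric set containing $1$ and the image of $E$. For a finite set $Y\subset X$, let $F_Y=\prod_{x\in Y}F_x$ and
\[
T=F_Y\,\Sigma\,F_Y\setminus\{1\}=\Big(\bigsqcup_{s\in\Sigma}F_{Y\cup sY}\,s\Big)\setminus\{1\}.
\]
This set is finite and symmetric, and it contains $E$ if $Y$ is large enough.

Write each $s\in\Sigma$ as a word in $A\cup B$, and enlarge $Y$ so that it contains $g\rho$ for every prefix $g$ of these words. Then $s\in C(Y)\subset C(Y\cup sY)$ for all $s\in\Sigma$. Since
\[
\sum_{w\in T}w=-1+\sum_{s\in\Sigma}q^{|Y\cup sY|}\,e_{Y\cup sY}\,s,
\]
Proposition~\ref{prop:basis} applies to the Markov operator of $T$.
\end{proof}

In the same way, for every finitely supported symmetric probability measure $\nu$ on $G_\omega$ and every sufficiently large finite $Y$, the switch--walk--switch operator
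\[
e_Y\,\nu\, e_Y=\sum_s\nu(s)\,e_{Y\cup sY}\,s
\]
has an orthonormal basis of finitely supported eigenfunctions.

The lamplighter group $\Z/2\Z\wr\Z$ also has a Cayley graph without any eigenvalue~\cite{GP}. The proof uses a homomorphism onto $\Z$, so it says nothing about torsion groups. We do not know whether the torsion group of Corollary~\ref{cor:growth} has a Cayley graph with continuous spectrum.

\end{document}
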